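# Quasiconformal maps of flag manifolds and free Carnot groups are smooth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Regularity Conjecture of Kleiner, Müller and Xie for the nilradicals of all parabolic subgroups of real semisimple Lie groups, and for all free Carnot groups. This gives a Liouville theorem, with no regularity hypothesis, for quasiconformal maps of every rigid flag manifold. It also proves Xie's bi-Lipschitz conjecture and Cornulier's pointed sphere conjecture for these rigid groups.

## 1. Introduction

A Carnot group is *rigid* if its smooth contact vector fields form a finite-dimensional space [OW].

**Regularity Conjecture** [KMX1]. *Every quasiconformal homeomorphism between open subsets of a rigid Carnot group is smooth.*

The conclusion is known for maps that are assumed to be $C^2$ [OW], or $C^1$ or Euclidean bi-Lipschitz [L]; see also [A]. Smooth contact maps of flag manifolds were classified in [Y, CDKR]. However, a quasiconformal map is a priori only Hölder continuous in Euclidean coordinates. Without extra regularity, the conjecture was known for:

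- groups whose graded automorphisms act conformally on the first layer [P, CaC];
- certain complex groups, and products of groups for which it holds [KMX1];
- the groups of unipotent upper triangular matrices over $\mathbb R$, $\mathbb C$ and $\mathbb H$ [KMX3]. Cowling had obtained an earlier version under a non-oscillation hypothesis, as described in [KMX3].

**Theorem A.** *Let $N$ be a rigid Carnot group that is either*

*(a) the nilradical of a parabolic subgroup of a real semisimple Lie group, or*

*(b) a free nilpotent group.*

*Then every quasiconformal homeomorphism between open subsets of $N$ is $C^\infty$.*

For simple groups, rigidity in (a) excludes only abelian groups, Heisenberg groups and two families of jet groups, over $\mathbb R$ or $\mathbb C$ [Y]. In particular, (a) covers the Iwasawa group of every noncompact simple Lie algebra except $\mathfrak{so}(n,1)$, $\mathfrak{su}(n,1)$, and $\mathfrak{sl}_3$ and $\mathfrak{sp}_4$ over $\mathbb R$ or $\mathbb C$. In (b), rigidity excludes only the abelian groups and the three-dimensional Heisenberg group. Both parts include Cartan's flat $(2,3,5)$ distribution.

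**Corollary B.** *Let $N$ be as in Theorem A.*

1. *If $N$ comes from a simple Lie algebra $\mathfrak g$, then every quasiconformal map between connected open subsets of the corresponding flag manifold is induced by an automorphism of $\mathfrak g$.*
2. *Quasiconformal maps between open subsets of $N$ are locally bi-Lipschitz, and quasiconformal maps $N\to N$ are affine.*
3. *Unless $N$ is an Iwasawa group of rank one, every quasi-isometry of the Heintze group $N\rtimes\mathbb R$, where $\mathbb R$ acts by dilations, fixes the special boundary point.*

Part 2 gives Xie's conjecture for $N$. That conjecture was known for nonrigid groups [KMX2] and, for global maps, when the first layer is reducible [LX]. Part 3 is the pointed sphere conjecture [Co] for $N\rtimes\mathbb R$. It was known for Heintze groups not of Carnot type [Ca], and for reducible first layer [LPX]. Free groups and nilradicals of maximal parabolics have irreducible first layer. We do not settle these conjectures for arbitrary Carnot groups.

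**Method.** Ciatti and Cowling [CC] determine the derivations of an Iwasawa algebra by restricting them to the subalgebras attached to root subsystems of rank one and two. They sort the roots by their angle with the highest root. We apply this idea to maps.

A quasiconformal map need not preserve these subalgebras, so we need substitutes for restriction. For a rank two subalgebra containing the highest root space, an intersection argument gives a linear equation for the inverse Pansu differential (Proposition 5). For a rank one subalgebra, restriction followed by projection gives conformal maps (§5.4). The $(2,3,5)$ group escapes both arguments and is treated with a positive null Lagrangian (§4.2).

## 2. Preliminaries

We identify $N$ with its Lie algebra $\mathfrak n=V_1\oplus\dots\oplus V_s$, where $s\ge2$, and write $x^{(j)}$ for the $V_j$-component of $x$. Elements of $\mathfrak n$ act as left-invariant vector fields. We write $\delta_r$ for the dilations, $d_H$ for the horizontal differential, and $\mathrm{Aut}$ for the group of graded automorphisms. For a graded subspace $\mathfrak l$, put $\nu(\mathfrak l)=\sum_j j\dim(\mathfrak l\cap V_j)$, and let $\nu=\nu(\mathfrak n)$. Covectors in $V_j^*$ have *weight* $j$, and weights add under exterior products.

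We use the following standard facts about a quasiconformal map $f:U\to U'$ [P, HK, KMX1].

- Both $f$ and $f^{-1}$ are locally quasisymmetric and locally Hölder, preserve null sets, and lie in the horizontal Sobolev space $W^{1,p}_{\rm loc}$ for some $p>\nu$.
- At almost every $x$, the map $f$ has a Pansu differential $Df(x)\in\mathrm{Aut}$, and $f^{-1}$ has differential $Df(x)^{-1}$ at $f(x)$. We call such points *good*.
- $Df|_{V_1}$ has bounded distortion. The Jacobian is $\det Df$, and its sign is the local degree.

We also use the approximation theorem of [KMX1].

**Approximation Theorem.** *Let $f\in W^{1,p}_{\rm loc}(U,N)$ with $p>\nu$. There are smooth maps $f_\rho$, converging locally uniformly to $f$, such that*
$$\int f_\rho^*\omega\wedge\eta\to\int Df^*(\omega\circ f)\wedge\eta$$
*whenever $\omega,\eta$ are smooth forms of complementary degrees, of weights at least $w$ and $\nu-w$ respectively, and $\eta$ has compact support in $U$.*

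Let $\tau$ be the exterior product of a basis of a $k$-dimensional graded subalgebra $\mathfrak l\subset\mathfrak n_{\mathbb C}$. Let $\beta$ be a closed left-invariant $(k-1)$-form of weight $\nu(\mathfrak l)-1$. Apply the theorem to the closed form $\iota_\tau\mathrm{vol}$ and to $d(\varphi\beta)$. This gives
$$\int \det Df\,\langle d_H\varphi\wedge\beta,\;Df^{-1}\tau\rangle=0\qquad(\varphi\in C_c^\infty(U)).\tag{1}$$

Two elementary remarks will be used repeatedly.

**(R1)** If $f^{(1)}$ is smooth, then so is $f$, with corresponding bounds. Indeed, $d_Hf^{(j+1)}$ is a polynomial in $f^{(1)},\dots,f^{(j)}$ and $d_Hf^{(1)}$.

**(R2)** Let $L,L'$ be subgroups generated by subspaces of $V_1$, and work in a flow box for the left cosets of $L$. Almost every plaque on which $Df\,\mathfrak l\subset\mathfrak l'$ holds a.e. is mapped into one coset of $L'$. Indeed, on such a plaque the induced map to $N/L'$ is Sobolev with zero horizontal derivative.

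Let $\mathcal U$ be the graded algebra of complex left-invariant differential operators. For a finite-dimensional graded space $E$, the module $\mathcal U\otimes E^*$ acts on $E$-valued functions. The next lemma is a form of the Tanaka–Spencer finite type criterion; compare [OW].

**Lemma 1.** *Let $\mathcal R\subset\mathcal U\otimes E^*$ be a graded left submodule. Suppose that $\mathcal R$ annihilates no function $e^{\xi(x^{(1)})}v$ with $0\ne\xi\in (V_1^*)_{\mathbb C}$ and $0\neq v\in E_{\mathbb C}$. Then $\mathcal R$ contains all homogeneous elements of large degree. In particular, distributions annihilated by $\mathcal R$ are locally polynomials of bounded degree.*

*Proof.* Let $M=(\mathcal U\otimes E^*)/\mathcal R$. By hypothesis, the finitely generated $S(V_1)_{\mathbb C}$-module $M/[\mathfrak n,\mathfrak n]M$ is supported at the origin. It is therefore finite-dimensional.

We deduce that $\dim M<\infty$, by induction on $\dim[\mathfrak n,\mathfrak n]$. The abelian case is trivial. Otherwise take $0\ne Z\in V_s$. By induction $M/ZM$ is finite-dimensional, so the graded module $M$ is finitely generated over $\mathbb C[Z]$. On the finite-dimensional $\mathfrak n$-module $M/(Z-1)M$, the element $Z\in[\mathfrak n,\mathfrak n]$ acts as the identity and has trace zero. So this module vanishes, and $M$ has rank zero over $\mathbb C[Z]$. ∎

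We need a version for functions that are not known to be integrable.

**Lemma 2.** *Let $W:U\to E$ be measurable, and let $(X_i,\zeta_i)\in V_1\times E^*$ be finitely many pairs. Assume that:*

*(i) for all nonzero $\xi\in(V_1^*)_{\mathbb C}$ and $v\in E_{\mathbb C}$, there is $i$ with $\xi(X_i)\zeta_i(v)\ne0$;*

*(ii) outside a fixed null set, $\zeta_i(W)$ agrees on each segment $r\mapsto xe^{rX_i}$ in $U$ with a polynomial of degree at most $m$.*

*Then $W$ locally agrees a.e. with a polynomial.*

*Proof.* It suffices to show that $W\in L^\infty_{\rm loc}$. For then $X_i^{m+1}\zeta_i(W)=0$ as distributions, and Lemma 1 applies.

Fix a ball $B\Subset U$ and a small $\rho>0$. By (i) and compactness, there is $c>0$ such that, for each $v$, the vectors $X_i$ indexed by $I(v)=\{i:|\zeta_i(v)|\ge c|v|\}$ span $V_1$. By (ii), for a.e. $y$ near $B$ and every $i\in I(W(y))$,
$$|W(ye^{rX_i})|\ge c'|W(y)|\quad\text{for at least half of the }r\in[-\rho,\rho].$$

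For a.e. $x\in B$ and each $k\le\dim N$, we construct indices $i_1,\dots,i_k$ and a set $S_k\subset[-\rho,\rho]^k$ such that:

- the map $\Gamma_k(r)=e^{r_1X_{i_1}}\cdots e^{r_kX_{i_k}}$ has generic rank $k$;
- $|S_k|\ge c_k$, and $|W(x\Gamma_k(r))|\ge c_k|W(x)|$ on $S_k$, where $c_k>0$ is independent of $x$.

For the inductive step, pass to a fixed fraction of $S_k$ on which $I(W(x\Gamma_k(r)))$ is a constant set $I$. The groups $e^{\mathbb RX_i}$, $i\in I$, generate $N$. So if $k<\dim N$, right multiplication by one of them does not preserve the Zariski closure of the image of $\Gamma_k$. Take that index as $i_{k+1}$ and apply the displayed inequality.

For $k=\dim N$ there are only finitely many possible maps $\Gamma_k$, so $|\Gamma_k(S_k)|$ is bounded below. Hence $|W|\ge c''|W(x)|$ on a set of measure at least $c''$ inside a fixed compact subset of $U$. Since $W$ is finite a.e., this bounds $|W(x)|$. ∎

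## 3. Pulling back flows

Let $\phi_t$ be either a one-parameter group of translations by elements of $V_s$, or the group $\delta_{e^t}$. Let $T:N\to\mathfrak n$ be its generator, written in the left-invariant frame. For quasiconformal $f$, put
$$\psi_t=f^{-1}\phi_tf,\qquad u_t(x)=x^{-1}\psi_t(x),\qquad W(x)=Df(x)^{-1}T^{(s)}(f(x))\in V_s .$$
The maps $\psi_t$ are uniformly quasiconformal and tend locally uniformly to the identity as $t\to0$.

The proofs in [OW, L] use the generator of $\psi_t$, which is not known to exist here. We use only its top component $W$, which we call a *velocity* of $f$.

If $x$ is good, $\rho\downarrow0$, $c_\rho\to c$ and $t/\rho^s\to\tau$, then
$$\delta_{1/\rho}\big(x^{-1}\psi_t(x\,\delta_\rho c_\rho)\big)\longrightarrow c\,e^{\tau W(x)}.\tag{2}$$
This follows by composing the blow-ups of $f$, $\phi_t$ and $f^{-1}$, and using $y^{-1}\phi_t(y)=tT(y)+O(t^2)$.

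**Lemma 3.** *Suppose that $V_s$ is the centre of $\mathfrak n$, and that every velocity of every quasiconformal map agrees a.e. with a smooth function. Then every quasiconformal map is smooth.*

*Proof.* Let $\mathcal F$ be the space of polynomials $h$ such that $h\circ f$ is smooth for every quasiconformal $f$. It is invariant under left translations and under $\mathrm{Aut}$.

The central flows show that $Df^{-1}|_{V_s}$ is smooth. Applied to $f^{-1}$, they show that its inverse is locally bounded. So, for the dilation flow, the components of $T^{(s)}$ lie in $\mathcal F$. They satisfy $ZT^{(s)}=sZ$ for $Z\in V_s$.

Put $S=\mathcal F\cap V_1^*$. For $h\in\mathcal F$, the covector $d_Hh(y)$ is the degree one part of $h(y\,\cdot)$, so it lies in $S$. For $\xi\in S$, the function $Df^*\xi=d_H(\xi\circ f)$ is smooth. Thus $Df^*|_S$ is smooth, and as before so is its inverse. The identity $d_H(h\circ f)=Df^*(d_Hh\circ f)$ now shows that $Xh\in\mathcal F$ for all $X\in V_1$.

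So $\mathfrak n$ acts on $\mathcal F$. The kernel of this action is an ideal that meets the centre trivially, hence is zero. It contains the annihilator of $S$ in $V_1$. Therefore $S=V_1^*$, and (R1) applies. ∎

**Proposition 4.** *Suppose that $V_1$ is a sum of subspaces, each of which is preserved by $Df$ a.e. and generates a subalgebra meeting $V_s$ trivially. Then every velocity of $f$ is locally a polynomial.*

*Proof.* Let $\mathfrak l$ be one of these subalgebras, and let $\mathfrak c\supset V_s$ be a graded complement to it. Every element of $N$ is uniquely $c\,l$ with $c\in\mathfrak c$ and $l\in L$. Put $z(c\,l)=c^{(s)}$. This is a homogeneous polynomial of degree $s$ that is constant on left cosets of $L$.

By (R2) and continuity, $\psi_t$ maps plaques into cosets of $L$. So, for $X\in\mathfrak l\cap V_1$,
$$z(u_t(xe^{rX}))=z(e^{-rX}u_t(x)).$$
The right side is a polynomial in $r$ of degree at most $s$. By (2), $z(u_t)/t\to W$ at good points. Hence, on the good points of each $X$-segment, $W$ agrees with a polynomial of degree at most $s$. Apply Lemma 2. ∎

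The next argument compares a topological intersection with a covering estimate, in the spirit of [G].

**Proposition 5.** *Suppose that $\mathfrak p,\mathfrak q$ are graded subalgebras with*
$$\mathfrak p\cap\mathfrak q=\mathbb RX,\qquad \mathfrak p+\mathfrak q=\ker\zeta,\qquad 0\ne X\in V_1,\quad 0\ne\zeta\in V_s^*.$$
*Then, for every velocity $W$, the function $\zeta(W)$ is constant on the good points of each $X$-segment in $U$.*

*If moreover $V_s$ is the centre and $\mathrm{Aut}^0$ acts irreducibly on $V_1$ and $V_s$, then every quasiconformal map is smooth.*

*Proof.* Let $P,Q$ be the corresponding subgroups.

*Step 1. For quasiconformal $\psi$, the map $x\mapsto(xP,\psi(x)Q)$ has null image in $N/P\times N/Q$.*

A ball of radius $r$ projects to sets of invariant measure $cr^{\nu-\nu(\mathfrak p)}$ in $N/P$ and $c'r^{\nu-\nu(\mathfrak q)}$ in $N/Q$. These exponents add up to $\nu+s-1$.

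Cover a compact set by balls $B_i$ of radius $r$ with the balls $\frac12B_i$ disjoint. Put $R_i=\max(r,\operatorname{diam}\psi B_i)$. Quasisymmetry gives $\sum R_i^\nu\le C$. So the image of the compact set has measure at most $C\sum R_i^{\nu+s-1}$, which tends to $0$ with $r$.

*Step 2. Constancy.* After translating and rescaling $X$, suppose that $x_0=0$ and $x_1=e^X$ are good points of a segment in $U$. Suppose that some number $b$ lies strictly between $\zeta W(x_0)$ and $\zeta W(x_1)$.

Write $\mathfrak p=\mathbb RX\oplus\mathfrak c$ with $\mathfrak c$ graded; then $\mathfrak c$ is an ideal of $\mathfrak p$. Choose $Z\in V_s$ with $\zeta(Z)=1$. Each $g\in N$ is uniquely $\kappa(g)e^{z(g)Z}q$ with $\kappa(g)\in\mathfrak c$ and $q\in Q$. So $(\kappa,z)$ are coordinates on $N/Q$. Left multiplication by $e^{rX}$ conjugates $\kappa$ and fixes $z$.

Let $D$ be a small closed Euclidean ball about $0$ in $\mathfrak c$. On the cylinder $\{e^{rX}c:0\le r\le1,\ c\in D\}\subset P\cap U$, consider the map
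$$F_t=(\kappa\circ\psi_t,\ z\circ\psi_t-bt),\qquad t>0\text{ small}.$$
Its first component does not vanish when $c\in\partial D$.

Suppose that the first component vanishes at points $x_ic_t$ of one end of the cylinder, along a sequence $t\to0$. Then $c_t\to0$. Put $\rho=d(0,c_t)+t^{1/s}$, where $d$ is the Carnot–Carathéodory distance. Along a subsequence, $\delta_{1/\rho}c_t\to c$ and $t/\rho^s\to\tau$, with $(c,\tau)\neq(0,0)$. By (2), $\kappa(ce^{\tau W(x_i)})=0$, which forces $\tau>0$. Also $z(ce^{\tau W(x_i)})=\tau\,\zeta W(x_i)$. Therefore
$$z(\psi_t(x_ic_t))/t\to\zeta W(x_i).$$

So, for small $t$, at the zeros of the first component of $F_t$, the second component has one sign on the end $r=0$ and the opposite sign on the end $r=1$. Deform the second component linearly to $\pm(r-\frac12)$, and then let $t$ decrease to $0$ in the first. This homotopy has no zeros on the boundary. It ends at the map $(e^{rX}ce^{-rX},\pm(r-\frac12))$. Hence $F_t$ has degree $\pm1$ at $0$.

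Degree is stable under perturbation. So, for all $x$ near $0$, the projection of $\psi_t(xP)$ to $N/Q$ contains a fixed open set. This contradicts Step 1.

*Step 3. Smoothness.* The same conclusion holds for each pair $(aX,\zeta a^{-1})$ with $a\in\mathrm{Aut}^0$. Fix nonzero complex $\xi$ and $v$. By irreducibility, $\xi(aX)$ and $\zeta(a^{-1}v)$ are nonzero analytic functions of $a\in\mathrm{Aut}^0$, so their product is nonzero. A basis chosen among the tensors $aX\otimes\zeta a^{-1}$ therefore satisfies condition (i) of Lemma 2. Lemmas 2 and 3 finish the proof. ∎

## 4. Free groups of step at least three

Let $\mathfrak f=\bigoplus_jF_j$ be the free Lie algebra on $V_1$, and let $\mathfrak n=\mathfrak f/\mathfrak f_{>s}$. The group $\mathrm{Aut}=GL(V_1)$ acts on $\mathfrak f$, and $\mathfrak f$ acts on distributions through $\mathfrak n$.

The horizontal part of a 1-form $\vartheta$ extends uniquely to a linear map $\hat\vartheta:\mathfrak f\to\mathcal D'(U)$ satisfying
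$$\hat\vartheta([A,B])=A\hat\vartheta(B)-B\hat\vartheta(A).$$
If $\vartheta$ is smooth, induction on the layers gives, for $X\in V_1$ and $Y\in V_s$,
$$\hat\vartheta([X,Y])=d\vartheta(X,Y)+(\text{left-invariant derivatives of components of }d\vartheta\text{ of weight}\le s).\tag{3}$$

For $\lambda\in F_{s+1}^*$, the left-invariant form $\omega_\lambda(A,B)=\lambda([A,B]^{(s+1)})$ on $N$ is closed and has weight $s+1$. Choose a smooth primitive $\vartheta_\lambda$. Apply (3) to $f_\rho^*\vartheta_\lambda$ and use the Approximation Theorem. Since $F_{s+1}=[F_1,F_s]$, we obtain
$$\widehat{f^*\vartheta_\lambda}(r)=\lambda(Df\cdot r)\qquad(r\in F_{s+1}).\tag{4}$$

### 4.1. Step at least four, or step three and at least three generators

Let $S\subset F_{s+1}$ be the span of the elements $\mathrm{ad}_X^sY$ with $X,Y\in V_1$. Let $E=S^\perp\subset F_{s+1}^*$. For $\lambda\in E$, the function $\mu=\lambda\circ Df$ takes values in $E$.

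Suppose that $\sum R_i\cdot r_i=0$ for the adjoint action, where $R_i\in U(\mathfrak f)$ and $r_i\in F_{s+1}$. Then (4) gives $\sum R_i\,\mu(r_i)=0$. We check that these equations satisfy the hypothesis of Lemma 1.

Suppose that $e^\xi\lambda'$ solves them, with $\xi\ne0$ and $\lambda'\in E_{\mathbb C}$. Regard $\xi$ as a character of $\mathfrak f_{\mathbb C}$. Then $\lambda'$ extends to a functional $\Lambda$ on $\mathfrak f_{>s}$ with $\Lambda([A,r])=\xi(A)\Lambda(r)$. Choose $X\in (V_1)_{\mathbb C}$ with $\xi(X)=1$. If $A,B\in\ker\xi$ are homogeneous with degrees adding up to $s+1$, then
$$\lambda'([A,B])=\Lambda(\mathrm{ad}_X^{2s}[A,B])=0 .$$
Indeed, in each term of the Leibniz expansion, one factor lies in $\mathfrak f_{>s}$ and the other in $\ker\xi$. These brackets, together with the elements $\mathrm{ad}_X^sY$, span $(F_{s+1})_{\mathbb C}$. So $\lambda'=0$.

Thus the action of $Df$ on $E$ is locally polynomial, and the same holds for $f^{-1}$.

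The module $S$ is generated by a highest weight vector, so it is irreducible. It is not contained in the second derived algebra $\mathfrak f''$, so $S\cap\mathfrak f''=0$. Take independent $X,Y\in V_1$, and a third independent vector $Y'$ if $s=3$. Put $Z=[X,Y]$. The space $\mathfrak f''\cap F_{s+1}$ contains $[Z,\mathrm{ad}_X^{s-3}Z]$ if $s\ge4$, and $[Z,[X,Y']]$ if $s=3$. These are nonzero vectors of nonzero $SL(V_1)$-weight. Hence $SL(V_1)$ acts nontrivially on $E$, and the kernel of $GL(V_1)\to GL(E)$ lies in $\{\pm1\}$.

It follows that locally $Df|_{V_1}=\pm a(x)$ a.e., with $a$ smooth and invertible. So $f$ is a local isometry from the smooth sub-Riemannian metric $|a(x)\,\cdot|$ to the standard one. Isometries of equiregular sub-Riemannian manifolds are smooth [CL]. ∎

### 4.2. The $(2,3,5)$ group

Now $V_1=\mathbb R^2$, $s=3$ and $F_4\cong S^2V_1\otimes\Lambda^2V_1$. For an $\mathfrak n$-valued function $v$, put
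$$\nabla_Yv=Yv+[Y,v],\qquad \mathcal Cv=(\nabla_Xv\bmod V_1)_{X\in V_1}.$$
Then $\nabla$ is a representation of $\mathfrak n$, and $\mathcal C$ is the linearised contact operator.

Lemma 1 applies to $\mathcal C$. Indeed, suppose that $\xi\neq0$ and $\xi(X)v+[X,v]\in (V_1)_{\mathbb C}$ for all $X\in(V_1)_{\mathbb C}$. Taking $X\in\ker\xi$ gives $v^{(2)}=0$. The equations for general $X$ then give $v^{(1)}=v^{(3)}=0$. So $\ker\mathcal C$ is a finite-dimensional space of polynomials.

Write $\psi=\psi_t$ and $u=u_t$, with $t>0$ so small that the Euclidean norm $|u|$ is at most $1$. Put
$$a=D\psi|_{V_1},\qquad \mathcal E=|u|\,(|u|+|d_Hu|).$$
As $\psi$ preserves orientation and $\det D\psi=(\det a)^5$, the matrix $a$ lies in a fixed cone $\mathcal K=\{|a|^2\le K\det a\}$. All constants below are independent of $t$. Differentiating $\psi(x)=x\,u(x)$ along $X\in V_1$ gives
$$\nabla_Xu=(a-1)X+O(\mathcal E),\qquad |d_Hu|\le C(|a-1|+|u|).\tag{5}$$
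In particular $\mathcal Cu=O(\mathcal E)$.

*Step 1. A divergence identity.* For a matrix coefficient $m$ of $GL_2$ on $F_4$, put
$$R_m(a)=m(a)-m(1)-dm_1(a-1).$$
We claim that $R_m(a)$ is a finite sum of left-invariant derivatives of functions that are $O(\mathcal E)$.

We may take $m(a)=\lambda(a\cdot r)$. For a smooth vector field $v$, define $b\in\mathfrak{gl}(V_1)$ by $bX=(\nabla_Xv)^{(1)}$, and let $b$ act on $\mathfrak f$ as a derivation. From $\nabla_{[X,Y]}=[\nabla_X,\nabla_Y]$ and induction on $j$,
$$\nabla_Yv\in b\cdot Y+V_1\oplus\dots\oplus V_{j-1}\qquad(Y\in V_j),$$
modulo left-invariant derivatives of $\mathcal Cv$. The Lie derivative satisfies $d\mathcal L_v\vartheta_\lambda=\omega_\lambda(\nabla v,\cdot)+\omega_\lambda(\cdot,\nabla v)$. So (3) gives
$$\widehat{\mathcal L_v\vartheta_\lambda}(r)=\lambda(b\cdot r)+(\text{left-invariant derivatives of }\mathcal Cv).$$
This is an identity of linear differential operators, so it holds for $v=u$. On horizontal vectors, $\psi^*\vartheta_\lambda=\vartheta_\lambda+\mathcal L_u\vartheta_\lambda+O(\mathcal E)$. The claim now follows from (4) and (5).

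*Step 2. Positivity.* The functions
$$m_0=a_{11}^2\det a,\qquad m_1=\det a\sum_{v\in\{e_1,\,e_2,\,e_1+e_2\}}(v\wedge av)^2$$
are matrix coefficients of $F_4$. We have $R_{m_1}=m_1$, and on $\mathcal K$ this is comparable to $\det a\cdot\operatorname{dist}(a,\mathbb R1)^2$. On scalar matrices,
$$R_{m_0}(l1)=(l-1)^2(l^2+2l+3)\ge2(l-1)^2 .$$

We claim that, for some $k$,
$$R_{m_0+km_1}(a)\ge|a-1|^2/k\qquad(a\in\mathcal K).\tag{6}$$
Otherwise take counterexamples $a_k$ and pass to a subsequence.

- If $a_k\to a\ne1$, then $m_1(a)=0$, so $a$ is scalar. Also $R_{m_0}(a)\le0$, which is false.
- If $a_k\to1$, divide by $|a_k-1|^2$. The limiting direction of $a_k-1$ is scalar, and the Hessian of $R_{m_0}$ is nonpositive on it. This is false.
- If $a_k\to\infty$, divide by $|a_k|^4$. The limit of $a_k/|a_k|$ is a nonzero scalar on which $m_0\le0$. This is also false.

This proves (6).

Test Step 1 against $\varphi^{2j}$, where $\varphi$ is a cutoff and $j$ is large. By (6), $\int\varphi^{2j}|a-1|^2\le C\int\varphi^j\mathcal E$. Now use (5) and absorb the gradient term. For balls $B\Subset B'$ and $n=\|u\|_{L^2(B')}$, we get
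$$\|u\|_{W^{1,2}(B)}\le Cn,\qquad\|\mathcal Cu\|_{L^1(B)}\le Cn^2.\tag{7}$$

*Step 3. Approximation by contact fields.* For smooth $v$, Lemma 1 expresses all high derivatives of $v$ through derivatives of $\mathcal Cv$. By Taylor's formula, $v$ is within $C\|\mathcal Cv\|_{C^q}$, in the $C^1$ norm, of a polynomial of bounded degree. Here $q$ is fixed. Such polynomials form a finite-dimensional space, so
$$\operatorname{dist}_{L^2(B)}(v,\ker\mathcal C)\le C\|\mathcal Cv\|_{C^q(B')}.$$

Let $v$ be a smooth average of $u$ over left translations of size $\varepsilon$. This averaging commutes with $\mathcal C$. By Hörmander's estimate, $W^{1,2}$ embeds locally in a Euclidean Sobolev space $H^\sigma$ with $0<\sigma<1$. Using (7) on intermediate balls, we obtain
$$\operatorname{dist}_{L^2(B)}(u,\ker\mathcal C)\le C(\varepsilon^\sigma n+\varepsilon^{-q'}n^2)$$
for a fixed $q'$. Optimising in $\varepsilon$ gives, for small $n$,
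$$\operatorname{dist}_{L^2(B)}(u,\ker\mathcal C)\le Cn^{1+\theta},\tag{8}$$
where $\theta>0$ does not depend on the balls.

*Step 4. Iteration.* Fix a ball $B_0\Subset U$. By (2), $u_t^{(3)}/t\to W$ a.e. Hence there is a set $A\subset B_0$ of positive measure on which $|u_t^{(3)}|\le Ct$ for all small $t$.

An element of $\ker\mathcal C$ is a polynomial and is determined by its top component. So $v\mapsto\|v^{(3)}\|_{L^2(A)}$ is a norm on $\ker\mathcal C$. By (8), for $B_0\subset B\Subset B'\Subset U$,
$$\|u_t\|_{L^2(B)}\le C\big(t+\|u_t\|_{L^2(B')}^{1+\theta}\big).$$

Hölder continuity gives $|u_t|\le Ct^{\kappa}$ for some $\kappa>0$. Finitely many iterations over nested balls therefore give $\|u_t\|_{L^2}\le Ct$ on a neighbourhood of $\overline{B_0}$. By (8), a subsequence of $u_t/t$ converges in $L^2(B_0)$ to an element of $\ker\mathcal C$. Thus $W$ is a polynomial on $B_0$, and Lemma 3 applies. ∎

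## 5. Parabolic nilradicals

Let $\mathfrak g$ be a real simple Lie algebra, with restricted root decomposition $\mathfrak m\oplus\mathfrak a\oplus\bigoplus_\gamma\mathfrak g_\gamma$. Let $\Delta$ be the set of simple roots and $\tilde\alpha$ the highest root. A nonempty subset $\Sigma\subset\Delta$ grades $\mathfrak g$ by $\Sigma$-height. The positive part is $\mathfrak n$, and we write $\mathfrak g^0$ for the part of degree zero.

We use the following standard facts.

- $V_1=\bigoplus_{\alpha\in\Sigma}V_\alpha$, where the $V_\alpha\supset\mathfrak g_\alpha$ are inequivalent irreducible $\mathfrak g^0$-modules.
- The centre of $\mathfrak n$ is $V_s$. It is irreducible and contains $\mathfrak g_{\tilde\alpha}$.
- If $N$ is rigid, then $\mathfrak g$ is the Tanaka prolongation of $\mathfrak n$ [Y, §5]. Hence $\mathrm{Aut}$ is the group of graded automorphisms of $\mathfrak g$, and every smooth contact diffeomorphism between connected open sets is induced by an automorphism of $\mathfrak g$.

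For a semisimple algebra, a rigid nilradical is a product of rigid nilradicals of simple algebras. The Regularity Conjecture holds for a product if it holds for the factors [KMX1]. So we assume that $\mathfrak g$ is simple, $N$ is rigid and $U$ is connected.

The next lemma adapts an argument of [KMX1, KMX3].

**Lemma 6.** *Let $\mathfrak n_{\mathbb C}=\mathfrak l\oplus\mathfrak i$, where $\mathfrak l$ is a graded subalgebra and $\mathfrak i$ is a graded ideal. Suppose that each $a\in\mathrm{Aut}$ satisfies either $a\mathfrak l=\mathfrak l$ or $\dim(a\mathfrak l\cap\mathfrak i)\ge2$. Then there is $h\in L^1_{\rm loc}(U)$ that is annihilated by $\mathfrak l$ and is nonzero exactly where $Df\,\mathfrak l=\mathfrak l$.*

*Proof.* Let $\tau$ be the exterior product of a basis of $\mathfrak l$. Let $\Omega$ be the pullback of a volume form on $\mathfrak n_{\mathbb C}/\mathfrak i$. Put $h=\det Df\,\langle\Omega,Df^{-1}\tau\rangle$.

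For horizontal $X\in\mathfrak l$, the form $\beta=\iota_X\Omega$ is closed. Under either alternative, the integrand in (1) equals $hX\varphi$. So $Xh=0$. These vectors $X$ generate $\mathfrak l$. ∎

### 5.1. Complex algebras

Suppose that $\mathfrak g$ is complex. Then $\mathfrak n_{\mathbb C}=\mathfrak n^{1,0}\oplus\mathfrak n^{0,1}$, and each automorphism preserves or exchanges these two ideals. Take $\mathfrak l=\mathfrak n^{0,1}$ in Lemma 6. The function $h$ is holomorphic, so it vanishes either identically or only on a null set.

Thus $Df$ is a.e. complex linear or a.e. antilinear. So $f^{(1)}$ is holomorphic or antiholomorphic, and (R1) applies.

From now on $\mathfrak g$ is not complex.

### 5.2. The case $|\Sigma|\ge2$

The differential $Df(x)$ permutes the spaces $V_\alpha$. We show that this permutation is constant.

For $I\subset\Sigma$, let $\mathfrak l_I$ be the subalgebra generated by the $V_\alpha$ with $\alpha\in I$. The remaining root spaces of $\mathfrak n$ form a complementary ideal. Join distinct $\alpha,\beta\in\Sigma$ by an edge when $[V_\alpha,V_\beta]\ne0$. This graph is connected, because the Dynkin diagram is connected. The hypothesis of Lemma 6 holds for $\mathfrak l_I$ when $I$ is an edge, and also when $I=\{\alpha\}$ with $\dim V_\alpha\ge2$.

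For such an $I$, apply Lemma 6 to the maps $a^{-1}f$, $a\in\mathrm{Aut}$, in a connected flow box. It shows that $Df\,\mathfrak l_I$ is a.e. constant on almost every plaque. By (R2) and continuity, every plaque is mapped into a coset of one of the finitely many groups $aL_I$. This group is unique, because $f$ is injective and two such groups intersect in lower dimension. So the plaques are partitioned into finitely many closed sets. Hence $Df\,\mathfrak l_I$ is constant.

If $|\Sigma|\ge3$, an automorphism of the graph is determined by its action on edges. If $\Sigma=\{\alpha,\beta\}$ and some automorphism exchanges $V_\alpha$ and $V_\beta$, then $\dim V_\alpha\ge2$, since otherwise $\mathfrak g=\mathfrak{sl}_3(\mathbb R)$ and $N$ is not rigid. So the permutation is constant in all cases.

After composing $f$ with an automorphism, $Df$ preserves each $V_\alpha$. Every root occurring in $V_s$ involves all elements of $\Sigma$, so $\mathfrak l_{\{\alpha\}}\cap V_s=0$. Proposition 4 and Lemma 3 show that $f$ is smooth.

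### 5.3. The case $\Sigma=\{\alpha\}$: reduction to rank two

If $\mathfrak g$ has real rank one, then $\mathrm{Aut}$ acts conformally and [CaC] applies. Suppose now that the rank is at least two and the restricted root system is reduced.

Suppose first that some root $\gamma$ of $V_1$ has the following property: the plane spanned by $\gamma$ and $\tilde\alpha$ contains only the roots $\pm\gamma$ and $\pm\tilde\alpha$. Choose a generic $H\in\mathfrak a$ with $\gamma(H)=\tilde\alpha(H)=0$. Decomposing $\mathfrak n$ by the sign of $\mathrm{ad}\,H$ gives
$$\mathfrak n=\mathfrak n_+\oplus(\mathfrak g_\gamma\oplus\mathfrak g_{\tilde\alpha})\oplus\mathfrak n_- .$$
The middle term is the rank two subalgebra $\mathfrak n^{\{\gamma,\tilde\alpha\}}$ of [CC]. Here it is abelian, and it normalises $\mathfrak n_\pm$. For nonzero $X\in\mathfrak g_\gamma$ and $\zeta\in\mathfrak g_{\tilde\alpha}^*$, put
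$$\mathfrak p=\mathfrak n_+\oplus\mathbb RX,\qquad\mathfrak q=\mathfrak n_-\oplus\mathfrak g_\gamma\oplus(\mathfrak g_{\tilde\alpha}\cap\ker\zeta).$$
These subalgebras satisfy the hypotheses of Proposition 5. So every quasiconformal map is smooth.

Now suppose that $\alpha\perp\tilde\alpha$. The roots in the plane of $\alpha$ and $\tilde\alpha$ form a system of one of three types.

- *Type $A_1\times A_1$.* Take $\gamma=\alpha$.
- *Type $G_2$.* Then $N$ is the $(2,3,5)$ group, treated in §4.2.
- *Type $B_2$.* Then $\alpha$ is long and $(\alpha+\tilde\alpha)/2$ is a root. In $B_n$ this forces $\alpha=e_1-e_2$, and in $C_n$ it forces $\alpha=2e_n$. Both give an abelian $\mathfrak n$, which is not rigid. In $F_4$ it forces $\alpha=\alpha_2$, in Bourbaki's numbering. There we take the short root $\gamma=\alpha_2+\alpha_3$. It is orthogonal to the long root $\tilde\alpha$, so their plane has type $A_1\times A_1$.

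Finally suppose that $\alpha\not\perp\tilde\alpha$. In type $A$, the algebra $\mathfrak n$ is abelian. Otherwise it is the $H$-type algebra attached to the highest root in [CC, §3], with centre $\mathfrak g_{\tilde\alpha}$. Rigidity forces $\dim\mathfrak g_{\tilde\alpha}>1$. By [H, Ch. X, Table VI], this means that $\mathfrak g=\mathfrak{sp}(p,p)$.

### 5.4. The remaining cases: reduction to rank one

It remains to treat $\Sigma=\{\alpha\}$, in rank at least two, for $\mathfrak{sp}(p,q)$ and for the other algebras with nonreduced root system. These are $\mathfrak{su}(p,q)$ with $p\ne q$, $\mathfrak{so}^*(4n+2)$, and $\mathfrak e_{6(-14)}$.

Let $\mathfrak r=\mathfrak g_\alpha\oplus\mathfrak g_{2\alpha}$, with group $R$. This is a rank one Iwasawa algebra. Since $\alpha$ is simple, the projection $\pi:\mathfrak n\to\mathfrak r$ along the other root spaces is a homomorphism.

Discard the contact grading of $\mathfrak e_{6(-14)}$, which is not rigid. The Satake diagrams in [H] then leave two possibilities.

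**(C)** The root $\alpha$ comes from two nodes joined by an arrow, each with coefficient one in the highest root of $\mathfrak g_{\mathbb C}$. Then $(V_1)_{\mathbb C}=V_+\oplus V_-$, with $V_\pm$ abelian of dimension at least two. This defines a complex structure on $V_1$, and every automorphism is linear or antilinear. The group $R$ is $\mathbb C$ or a Heisenberg group, with its usual complex structure.

**(H)** Either $R$ is a quaternionic Heisenberg group, or $R=\mathbb R^4$. In the second case $\mathfrak m$ acts on $\mathbb R^4$ as $\mathfrak{so}(4)$, through the two black nodes adjacent to $\alpha$, and no diagram automorphism exchanges these nodes.

Let $G^+$ be the group of complex linear automorphisms in case (C), and all of $\mathrm{Aut}$ in case (H).

**Lemma 7.** *For $a\in G^+$, the map $\pi a|_{\mathfrak r}$ is either zero or an orientation-preserving conformal automorphism of $\mathfrak r$.*

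*Proof.* By the Bruhat decomposition, a dense set of elements of $G^+$ have the form $n_+mn_-$. Here $n_\pm$ lie in the unipotent groups of the positive and negative roots of $\mathfrak g^0$, and $m\in G^+$ centralises $\mathfrak a$. As $\alpha$ is simple, $n_-$ fixes $\mathfrak r$ pointwise and $\pi n_+=\pi$. So $\pi a|_{\mathfrak r}=m|_{\mathfrak r}$. This map is conformal, because the centraliser of $\mathfrak a$ is compact modulo $\exp\mathfrak a$.

In case (C), it is a unitary map times a dilation, so it preserves orientation. The graded automorphism group of a quaternionic Heisenberg group is connected. On $\mathbb R^4$, reversing orientation would exchange the two ideals of $\mathfrak{so}(4)$, which is excluded. The general case follows by continuity. ∎

**Lemma 8.** *$Df$ lies a.e. in a single coset of $G^+$.*

*Proof.* Only case (C) needs proof. Let $\chi$ be the indicator function of the set $\{Df\in G^+\}$. For independent $X,Y\in V_+$, put $b=\det Df\,Df^{-1}(X\wedge Y)$. Then $b\in\Lambda^2V_+$ where $\chi=1$, and $b\in\Lambda^2V_-$ elsewhere. For every $\beta\in(V_1^*)_{\mathbb C}$,
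$$\int\langle d_H\varphi\wedge\beta,\chi b\rangle=0.$$
This is (1) if $\beta$ annihilates $V_-$, and it is trivial if $\beta$ annihilates $V_+$.

Let $X_j$ be a basis of $V_1$, with dual basis $\theta^j$. For smooth $g,h$ with $g$ compactly supported, take $\varphi=gX_jh$ and $\beta=\theta^j$, and sum over $j$. The second derivatives of $h$ cancel because $V_+$ is abelian. We get
$$\int\langle d_Hg\wedge d_Hh,\chi b\rangle=0.$$
Since $b\in L^{\nu/(\nu-2)}_{\rm loc}$, this extends to $g,h\in W^{1,\nu}_{\rm loc}$ with $g$ compactly supported.

Take $g=\varphi\circ f$ with $\varphi\in C_c^\infty(U')$, and $h=\xi(f^{(1)})$ with $\xi(X)=0$ and $\xi(Y)=1$. Changing variables gives $X(\chi\circ f^{-1})=0$. This holds for all $X\in V_+$. Since $\chi$ is real, it also holds for $X\in V_-$. So $\chi$ is constant. ∎

The next lemma uses a classical argument from the theory of quasiregular maps. Let $w=\nu(\mathfrak r)$, and let $B_r$ denote the ball of radius $r$ about the identity in $R$.

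**Lemma 9.** *Let $\Phi\in W^{1,p}(B_4,R)$, with $p>w$, be sufficiently close to the identity in the uniform norm. Suppose that $D\Phi$ is a.e. either zero or an orientation-preserving conformal automorphism. Then $\Phi$ is smooth on $B_{1/2}$, and its derivatives there have bounds independent of $\Phi$.*

*Proof.* Let $y\in\Phi(B_1)$ and $0<\delta\le1$. Let $O$ be a component of $\Phi^{-1}(B(y,\delta))$; then $O\Subset B_3$. The Approximation Theorem gives the degree formula
$$\int_O(\varphi\circ\Phi)\det D\Phi=\deg(\Phi|_O)\int\varphi\qquad(\varphi\in C_c(B(y,\delta))).$$
Now $\det D\Phi=\|D\Phi|_{\mathfrak g_\alpha}\|^w$, and $\Phi$ is not constant on $O$. So each component has degree at least one. The total degree is one, so there is only one component. Letting $\delta\to0$, we see that $\Phi^{-1}(y)$ is connected.

Choose $g_k\in C_c^\infty(B(y,1))$, equal to $1$ near $y$, with $\int|d_Hg_k|^w\to0$. By the degree formula, $g_k\circ\Phi$ has the same energy as $g_k$. So $\Phi^{-1}(y)$ has zero $w$-capacity. A nondegenerate continuum has positive $w$-capacity [HK]. Hence $\Phi$ is injective on $B_1$, and so it is $1$-quasiconformal there.

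By Liouville's theorem [CaC, CO1], $\Phi|_{B_1}$ is holomorphic if $R=\mathbb C$, and is a Möbius transformation otherwise. In the first case the bounds follow from Cauchy's estimates. In the second they follow because the Möbius transformations close to the identity on $B_1$ form a relatively compact set. ∎

We now finish the proof of Theorem A(a). Fix $x_0\in U$. For $g\in N$ near the identity, put $\psi_g(x)=f^{-1}(g\,f(x))$. These maps are defined near $x_0$ and converge uniformly there to the identity as $g\to0$. By Lemma 8, $D\psi_g\in G^+$ a.e.

Let $a,b\in\mathrm{Aut}^0$ with $\pi ba|_{\mathfrak r}\ne0$. On a small fixed ball of $R$, consider
$$\Phi(p)=(\pi ba|_R)^{-1}\,\pi b\big(x^{-1}\psi_g(x\,a(p))\big).$$
By Lemma 7 and Fubini's theorem, after rescaling, $\Phi$ satisfies the hypotheses of Lemma 9 for all small $g$ and a.e. $x$ near $x_0$. Hence $X^k(\pi b\,\psi_g^{(1)})$ is bounded near $x_0$, uniformly in $g$, for every $k$ and every $X\in a\mathfrak g_\alpha$.

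By irreducibility, we can choose finitely many $a_i$ with $\sum_ia_i\mathfrak g_\alpha=V_1$. We can then choose finitely many $b_j$, in the dense open set where $\pi ba_i|_{\mathfrak r}\ne0$ for all $i$, such that the maps $\pi b_j$ have no common kernel in $V_1$. So there is a basis $X_l$ of $V_1$ such that each $X_l^k\psi_g^{(1)}$ is uniformly bounded near $x_0$.

The operator $\sum_lX_l^{2k}$ is a Rockland operator, so it locally controls in $L^2$ all horizontal derivatives of order $2k$ [HN]. By Sobolev embedding and (R1), the maps $\psi_g$ are bounded in every $C^k$ near $x_0$. In particular $\psi_g\to\mathrm{id}$ in $C^1$.

Take a smooth probability density $\varphi$ supported very near the identity. Averaging in exponential coordinates, put
$$F(x)=\int\varphi(g)\,\psi_g(x)\,dg,\qquad h(y)=\int\varphi(g)\,f^{-1}(gy)\,dg .$$
Then $F$ is a smooth local diffeomorphism at $x_0$, the convolution $h$ is smooth, and $F=h\circ f$. So $f^{-1}=F^{-1}\circ h$ is smooth near $f(x_0)$. Exchanging the roles of $f$ and $f^{-1}$ completes the proof of (a).

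The free group of step two on $r\ge3$ generators is a parabolic nilradical of $\mathfrak{so}(r,r+1)$. Together with §4, this proves (b). ∎

## 6. Proof of Corollary B

Part 1 follows from Theorem A and the classification of smooth contact maps recalled in §5.

Smooth contact diffeomorphisms are locally bi-Lipschitz. Smooth global quasiconformal maps of a rigid Carnot group are affine [CO2]. This proves part 2.

For part 3, recall that quasi-isometries of $N\rtimes\mathbb R$ induce quasi-Möbius homeomorphisms of $N\cup\{\infty\}$. Those that fix $\infty$ are quasisymmetric on $N$, hence affine by part 2. Suppose that one of them moves $\infty$. Composing it with translations gives a quasi-Möbius map $\sigma$ that exchanges $0$ and $\infty$.

Since $N$ is not an Iwasawa group of rank one, there is a diagonalisable $a\in\mathrm{Aut}$ with positive eigenvalues on both sides of $1$. The map $b=\sigma a\sigma^{-1}$ fixes $0$ and $\infty$, so $b\in\mathrm{Aut}$.

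The set $\{y\in N:b^ny\to0\}$ is a linear subspace. It contains the image under $\sigma$ of the set $\{x:a^nx\to\infty\}$, which has nonempty interior. So this subspace is all of $N$. Then $a^nx\to\infty$ for every $x\ne0$. This is false for a contracted eigenvector of $a$. ∎
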